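\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Bm}{\mathbf B_-}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1: #2.}\ }

\theoremstyle{plain}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{cor}[thm]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{\sc Example}
\newtheorem{rmk}[thm]{\sc Remark}
\numberwithin{equation}{section}

\title{Pluricanonical extension without positivity hypotheses}
\author{Claude}
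\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a simple normal crossing divisor on a compact K\"ahler manifold $X$, and let $F=K_X+S+L$, where $L$ has a positively curved metric with mild singularities. For every $m>1$ we determine the image of the restriction map $H^0(X,mF)\to H^0(S,mF|_S)$. A section extends if and only if it has the vanishing imposed by the non-nef locus of $F$ and takes equal values at the two points where $S$ meets certain rational curves. We assume neither that $F$ is nef nor that $F-\delta S$ is pseudo-effective. The dlt extension theorems of Cao--P\u aun and Li--Wang--Zhou--Zhu are special cases.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article gives a necessary and sufficient condition for a pluricanonical section, defined on the reduced part of a boundary divisor, to extend to the ambient compact K\"ahler manifold.

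Cao and P\u aun \cite[Theorem~1.1]{CP} consider a projective $\bbQ$-factorial dlt pair $(Y,\Delta_Y)$ such that $K_Y+\Delta_Y$ is nef and $K_Y+(1-\delta)\Delta_Y$ is pseudo-effective for some $\delta>0$. They prove that, in sufficiently divisible degree, all log pluricanonical sections extend from the reduced boundary of a log resolution. Li, Wang, Zhou and Zhu \cite[Theorems~1.2 and~1.3]{LWZZ} have since proved the same statement for compact K\"ahler pairs, together with the K\"ahler form of the dlt extension conjecture of \cite{DHP}. We remove both positivity hypotheses, and we allow a twist by a line bundle with a singular metric. In this generality a section can fail to extend for two evident reasons. Our theorem says that there is no other.
\medskip

\noindent\textbf{Setting.} Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$. Let $S=\sum S_i$ be a reduced divisor with simple normal crossings (snc), with canonical section $f_S$. Let $L$ be a $\bbQ$-line bundle with a positively curved metric $e^{-\varphi_L}$. Our only assumption is that $(X,S+\lambda\varphi_L)$ is log canonical for some $\lambda>1$, in the sense that
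\begin{equation}\label{lc}
\bigl(|f_S|^2e^{\lambda\varphi_L}\bigr)^{-c}\in L^1_\loc\qquad\text{for all }0<c<1 .
\end{equation}
This holds, for instance, if $L=B+A$, where $S+B$ is an snc boundary with $\lfloor S+B\rfloor=S$ and $A$ has a positively curved metric with zero Lelong numbers. We put
\[
F:=K_X+S+L .
\]
We fix a rational number $m>1$ and a line bundle, denoted by $mF$, with first Chern class $m\,c_1(F)$.
\smallskip

The first obstruction comes from rational curves. We call \emph{link} a smooth rational curve $C\subset X$ with trivial normal bundle which meets $S$ transversally in exactly two points and satisfies $F\cdot C=0$. Then $mF|_C$ is trivial, so the values of a section $u\in H^0(S,mF|_S)$ at these two points can be compared. We say that $u$ is \emph{constant on links} if they agree for every link.

The second obstruction comes from the non-nef locus. For $\ep>0$, let $\varphi_\ep$ be a weight on $F$ with minimal singularities among those with curvature $\geq-\ep\omega$. We set $\varphi_\ep\equiv-\infty$ if there is no such weight. The non-nef locus $\Bm(F)$ is the set of points where some $\varphi_\ep$ has a positive Lelong number. Let $P$ be a prime divisor over a component $S_i\not\subset\Bm(F)$, and let $a_P$ be its log discrepancy with respect to $(S_i,(S-S_i)|_{S_i})$. In terms of generic Lelong numbers along $P$, we define
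\[
\sigma_P:=\lim_{\ep\to0}\nu(\varphi_\ep|_{S_i},P),\qquad
b_P:=1-a_P+\nu(\varphi_L|_{S_i},P).
\]
Both may be infinite. When $L$ is an snc boundary divisor, $b_P$ is the coefficient of $P$ in the crepant pull-back of the boundary induced on $S_i$.

\begin{thm}\label{main}
In the setting above, the following are equivalent for $u\in H^0(S,mF|_S)$.
\begin{enumerate}[\rm (a)]
\item The section $u$ extends to a section of $mF$ on $X$.
\item The section $u$ is constant on links, and for every $\ep>0$ there is a constant $C_\ep$ with
\begin{equation}\label{bound}
|u|^2\leq C_\ep\, e^{m\varphi_\ep}\qquad\text{on }S.
\end{equation}
\item The section $u$ is constant on links, it vanishes on the components of $S$ contained in $\Bm(F)$, and
\begin{equation}\label{van}
\ord_P(u)\geq m\min\{\sigma_P,b_P\}
\end{equation}
for every prime divisor $P$ over any of the other components.
\end{enumerate}
\end{thm}

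If $F$ is nef, the weights $\varphi_\ep$ are bounded and only the condition on links remains. The deformations of a link fill an open set, so a pseudo-effective class has nonnegative degree on it. Hence there are no links if $F-\delta S$ is pseudo-effective for some $\delta>0$. Each of the two positivity hypotheses in \cite{CP,LWZZ} thus serves to exclude one of the two obstructions. In the notation of these papers, we obtain the following.

\begin{cor}\label{cornef}
Let $(Y,\Delta_Y)$ be a compact K\"ahler log canonical pair. Let $A$ be a $\bbQ$-line bundle on $Y$ with a smooth semipositive metric, for instance $A=0$, and assume that $F_Y:=K_Y+\Delta_Y+A$ is nef. On a K\"ahler log resolution $\pi:X\to Y$, write
\[
K_X+S+B=\pi^*(K_Y+\Delta_Y)+E,
\]
where $S$ is reduced, $B,E\geq0$, $\lfloor B\rfloor=0$, and no two of $S,B,E$ share a component. Let $m\geq2$ be any integer such that $m(K_Y+\Delta_Y)$ and $mA$ are line bundles. Then the image of
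\[
H^0(X,m\pi^*F_Y)\longrightarrow H^0(S,m\pi^*F_Y|_S)
\]
consists exactly of the sections which are constant on the links of $F=\pi^*F_Y+E$. In particular, this map is surjective if there is no link.
\end{cor}

The vanishing condition is also empty in many situations where $F$ is not nef.

\begin{cor}\label{corstrata}
Let $L=B+A$, where $S+B$ is an snc boundary with $\lfloor S+B\rfloor=S$ and $A$ has a smooth semipositive metric. Assume that no stratum of $S+B$ lying in $S$ is contained in $\Bm(F)$. Then a section of $mF|_S$ extends to $X$ if and only if it is constant on links.
\end{cor}

Theorem~\ref{main} is false for $m=1$, and it is false if $L$ is only assumed to be nef; see Section~\ref{secend}. It gives no estimate for the norm of the extension.

Conditions of the form \eqref{van} go back to Hacon--McKernan \cite{HM}, for projective plt pairs whose boundary contains an ample divisor. Demailly--Hacon--P\u aun \cite[Theorem~1.7]{DHP} replaced the ample divisor by a hypothesis on the support of a member of the log canonical class. The role of $\mathbb P^1$-fibrations is known from Fujino's admissible sections \cite{Fuj} and from Koll\'ar's $\mathbb P^1$-links \cite{Kol}; for the related connectedness theorems see \cite{Bir,FS,Das}. When $L$ is a boundary divisor and $m$ is sufficiently divisible, the nef case can also be approached through the abundance theorems announced in \cite{OpenAI2,HL}. We do not use abundance, and it fails in our setting: on the blow-ups of $\mathbb P^2$ in \cite{Bru}, take $S\in|-K_X|$ and $L=-K_X$, which is semipositive but not semiample.
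\medskip

We now outline the proof. Write
\[
mF=K_X+S+M,\qquad M:=(m-1)F+L,
\]
so that the obstruction to extending $u$ is a class in $H^1(X,K_X+M)$. We first deduce \eqref{bound} from \eqref{van}, using a minimal model of $c_1(F)+\ep\{\omega\}$. We then show that \eqref{bound} yields square integrable representatives of the obstruction. The rest of the argument depends on whether $K_X+M$ is pseudo-effective.

If it is, we follow the scheme of \cite{CP}. The metric with minimal singularities on $F$ is controlled by a theorem of \cite{LWZZ}, which builds on \cite{OpenAI1,CP}. The obstruction is then killed by approximate solutions of a $\dbar$ equation, as in \cite{CDM}.

If it is not, the minimal metric can be too singular for this method (Example~\ref{exmetric}). We use instead the fibration defined by the pseudo-effective threshold of $K_X+M$. The main point is that the obstruction is locally trivial over the corresponding minimal model. It is therefore given by a section of a torsion-free sheaf on the base, and this sheaf is zero unless the general fibres are links.

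Besides classical results, the proof relies on two recent preprints, \cite{LWZZ} and \cite{HX}. The statements we need are Theorems~\ref{lwzz} and~\ref{hx}.
\medskip

\noindent\textbf{Organization of the article.}
Section~\ref{secpre} collects the tools. Section~\ref{secmin} treats the minimal metrics, and Section~\ref{seclift} constructs local extensions. The two cases above occupy Sections~\ref{secI} and~\ref{secII}. Section~\ref{secend} completes the proofs and contains the examples.

\section{Preliminaries}\label{secpre}

\subsection{Weights and multiplicities}
We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\dbar$. By the $\partial\dbar$-lemma, a closed current in $c_1(G)$ defines a weight on $G$, so numerically trivial factors play no role. In integrals and inequalities, smooth reference weights are understood. The canonical weight of a real divisor $D$ is written $\log|s_D|^2$.

Let $\Gamma$ be a prime divisor on a smooth modification $\wt X$ of $X$, and put $A_X(\Gamma):=1+\ord_\Gamma K_{\wt X/X}$. We denote by $\nu(\psi,\Gamma)$ the generic Lelong number along $\Gamma$ of the pull-back of a quasi-psh function $\psi$, with the normalization $\nu(\log|h|^2,\Gamma)=\ord_\Gamma h$. For quasi-psh functions $\psi_1,\psi_2$ we have
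\begin{equation}\label{val}
e^{\psi_1-\psi_2}\in L^1_\loc\quad\Longrightarrow\quad\nu(\psi_2,\Gamma)\leq\nu(\psi_1,\Gamma)+A_X(\Gamma).
\end{equation}
To see this, change variables near a very general point of $\Gamma$. After the divisorial part is removed, $\psi_1$ has zero Lelong number there, and Skoda's theorem and H\"older's inequality apply. In particular, \eqref{lc} gives
\begin{equation}\label{lc2}
\lambda\,\nu(\varphi_L,\Gamma)\leq A_X(\Gamma)-\ord_\Gamma S,\qquad
|f_S|^{2b-2}e^{-\varphi_L}\in L^1_\loc\quad\text{for all }b>0 .
\end{equation}

For a smooth closed form $\theta$ in a pseudo-effective class $\xi$, let $V_\theta$ be the largest nonpositive $\theta$-psh function. The minimal multiplicity of $\xi$ along $\Gamma$ is
\[
\sigma(\xi,\Gamma):=\lim_{\ep\to0}\nu(V_{\theta+\ep\omega},\Gamma)\leq\nu(V_\theta,\Gamma).
\]
The numbers under the limit increase as $\ep$ decreases, and $\sigma(\cdot,\Gamma)$ is convex \cite{Bou}. If $F$ is pseudo-effective, $\varphi_0$ denotes a psh weight on $F$ with minimal singularities.

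We use Demailly's approximation theorems in three forms; see \cite{Dem92} and \cite[Theorem~2.3]{DPS01}. For an ideal sheaf $\mathfrak a$, we write $|\mathfrak a|^2$ for the sum of the squared moduli of local generators.
\begin{enumerate}[\rm (i)]
\item If $\phi$ is quasi-psh, then $k\phi\leq\log|\cI(k\phi)|^2+O(1)$. Hence $\ord_\Gamma\cI(k\phi)\leq k\,\nu(\phi,\Gamma)$.
\item If $\phi$ is a psh weight and $\ep>0$, there is a weight $\tau\geq\phi$ with analytic singularities such that $dd^c\tau\geq-\ep\omega$.
\item A psh weight is the limit of a decreasing sequence of weights, each smooth outside a proper analytic subset, whose curvatures are $\geq-\ep_k\omega$ with $\ep_k\to0$.
\end{enumerate}

\subsection{Adjoint classes}
We say that a closed positive $(1,1)$-current $T$ is \emph{klt} if its local potentials $\psi$ satisfy $e^{-\psi}\in L^1_\loc$.

\begin{thm}[{\cite[Theorem~1.1]{LWZZ}}]\label{lwzz}
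Let $T$ be a klt current on $X$ such that $\xi=c_1(K_X)+\{T\}$ is pseudo-effective, and let $\theta\in\xi$ be smooth. Then, for every $k>0$, the functions $e^{k(V_{\theta+\ep\omega}-V_\theta)}$ tend to $1$ in $L^1(X)$ as $\ep\to0$.
\end{thm}

By \eqref{val}, this gives $\nu(V_\theta,\Gamma)\leq\sigma(\xi,\Gamma)+A_X(\Gamma)/k$ for all $k$. Therefore
\begin{equation}\label{klteq}
\nu(V_\theta,\Gamma)=\sigma(\xi,\Gamma)\qquad\text{for every $\Gamma$ over $X$.}
\end{equation}

A klt K\"ahler current with analytic singularities defines a generalized klt pair with big boundary on $X$. Indeed, on a log resolution it is the sum of a divisor and of a current with nef class. For such pairs, the existence of good log terminal models, due to Hacon and Xie, reads as follows.

\begin{thm}[{\cite[Theorems~1.1, 1.4 and~1.5]{HX}}]\label{hx}
Let $T$ be a klt K\"ahler current with analytic singularities on $X$ such that $\xi=c_1(K_X)+\{T\}$ is pseudo-effective. Then there exist
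\begin{itemize}
\item a bimeromorphic map $X\dashrightarrow X'$, whose inverse contracts no divisor, to a normal compact K\"ahler space on which every reflexive sheaf of rank one is $\bbQ$-Cartier;
\item a surjective morphism $g:X'\to Z$ with connected fibres to a normal compact space with a K\"ahler form $\eta$,
\end{itemize}
with the following property. On a common resolution $p:\wh X\to X$, $q:\wh X\to X'$, and with $f:=g\circ q$, we have
\begin{equation}\label{zar}
p^*\xi=\{f^*\eta\}+\{E\}.
\end{equation}
Here $E\geq0$ is a $q$-exceptional real divisor whose support contains the strict transform of every divisor contracted by $X\dashrightarrow X'$.
\end{thm}

We always take $\wh X$ K\"ahler, $q$ projective, and all divisors under consideration on $\wh X$ snc. Every $p$-exceptional divisor is $q$-exceptional. Since $E$ is $q$-exceptional and $X'$ is normal, every closed positive current in $p^*\xi$ dominates $[E]$. On the other hand, $f^*\eta+[E]$ is such a current. Thus, for smooth $\theta\in\xi$,
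\begin{equation}\label{minE}
p^*V_\theta=\log|s_E|^2+O(1).
\end{equation}

We also use the negativity lemma (see \cite[Section~2]{HX}). If $h$ is a projective bimeromorphic morphism of normal spaces and $D$ is an $\mathbb R$-Cartier divisor such that $-D$ is $h$-nef and $h_*D\geq0$, then $D\geq0$.

\subsection{\texorpdfstring{$L^2$}{L2} estimates}
The next lemma is the untwisted case of the estimate with error term used in \cite{CDM}.

\begin{lem}\label{L2}
Let $(\Omega,\omega)$ be a K\"ahler manifold of dimension $n$ which admits a complete K\"ahler metric. Let $H$ be a smooth weight on a line bundle $M$ such that
\[
\sqrt{-1}\partial\dbar H\geq\rho\,\sqrt{-1}\partial\Psi\wedge\dbar\Psi-\ep\omega,
\]
where $\Psi$ and $\rho>0$ are smooth real functions and $\ep>0$. Let $\zeta=\dbar\Psi\wedge\zeta_0+\zeta_1$ be a $\dbar$-closed $M$-valued $(n,1)$-form such that
\[
I:=\int_\Omega\rho^{-1}|\zeta_0|^2e^{-H}+\frac1\ep\int_\Omega|\zeta_1|^2e^{-H}<\infty .
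\]
Then $\zeta=\dbar v+w$, where $\int_\Omega|v|^2e^{-H}+\frac1{2\ep}\int_\Omega|w|^2e^{-H}\leq I$.
\end{lem}

\begin{proof}
Suppose first that $\omega$ is complete and $\zeta\in L^2$. For a $\dbar$-closed form $h$ in the domain of $\dbar^*$, the Bochner--Kodaira--Nakano inequality gives
\[
\int_\Omega\rho\,|(\dbar\Psi\wedge\cdot)^*h|^2e^{-H}+\ep\|h\|^2\leq\|\dbar^*h\|^2+2\ep\|h\|^2 .
\]
Hence $|\langle\zeta,h\rangle|^2\leq I(\|\dbar^*h\|^2+2\ep\|h\|^2)$. By projecting onto $\ker\dbar$, we get the same inequality on the whole domain of $\dbar^*$. The Hahn--Banach theorem provides $v$ and $w$.

In general, replace $\omega$ by $\omega+s\omega_1$, where $\omega_1$ is a complete K\"ahler metric dominating $\sqrt{-1}\partial\dbar H+\ep\omega$. Then $\zeta\in L^2$, the curvature hypothesis persists, and $I$ does not increase. We conclude by taking weak limits as $s\to0$.
\end{proof}

\section{Metrics with minimal singularities}\label{secmin}

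From here until the end of Section~\ref{secII}, we assume that $F$ is pseudo-effective. We first show that the divisorial conditions \eqref{van} imply the bound \eqref{bound}. Minimal models of the perturbed classes were used in a similar way for families in \cite{LPWZ,LW}.

\begin{prop}\label{propbound}
Suppose that $u\in H^0(S,mF|_S)$ vanishes on the components of $S$ contained in $\Bm(F)$ and satisfies \eqref{van} on the others. Then \eqref{bound} holds for every $\ep>0$.
\end{prop}

\begin{proof}
Fix $\ep>0$ and a component $S_i$ on which $u\not\equiv0$. Then $S_i\not\subset\Bm(F)$.

\step{1}{A minimal model}
Choose a weight $\tau_L\geq\varphi_L$ with analytic singularities such that $dd^c\tau_L\geq-\frac\ep2\omega$, and a smooth form $\theta_S\in c_1(S)$. For small $b>0$,
\[
T:=(1-b)[S]+b\theta_S+dd^c\tau_L+\ep\omega
\]
is a K\"ahler current, and it is klt by \eqref{lc2}. We apply Theorem~\ref{hx} to $\xi=c_1(F)+\ep\{\omega\}$. By \eqref{minE},
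\begin{equation}\label{phiE}
p^*\varphi_\ep=\log|s_E|^2+O(1).
\end{equation}
The strict transform $\wh S$ of $S_i$ is therefore not a component of $E$, and $S':=q(\wh S)$ is a divisor. Let $h:\wh S\to S'^\nu$ be the induced bimeromorphic morphism to the normalization of $S'$.

\step{2}{Comparison with the different}
We may assume that $p^*dd^c\tau_L=[D]+\beta$, where $D\geq0$ is a divisor and $\beta+\ep p^*\omega$ is a positive current with bounded potentials. By \eqref{lc2}, $\wh S$ is not a component of $D$. Define a divisor $\Theta$ and a $q$-exceptional divisor $\Theta_0$ by
\[
\Theta:=p^*S-\wh S-K_{\wh X/X}+D,\qquad K_{\wh X}+\wh S+\Theta_0=q^*(K_{X'}+S').
\]
We have $c_1(K_{\wh X}+\wh S+\Theta)+\{\beta+\ep p^*\omega\}=p^*\xi$. By \eqref{zar}, the divisor $-(\Theta-E-\Theta_0)$ has the same degree as $\beta+\ep p^*\omega$ on the curves contracted by $q$, so it is $q$-nef. Moreover $q_*(\Theta-E-\Theta_0)\geq0$. The negativity lemma gives $\Theta-E\geq\Theta_0$.

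None of these divisors contains $\wh S$. The divisor $h_*(\Theta_0|_{\wh S})$ is the different of $(X',S')$, which is effective \cite[Proposition~4.5]{Kol}; this is a local statement about surface sections, so it holds for analytic spaces as well. Consequently, if $P\subset\wh S$ is a prime divisor which is not contracted by $h$, then
\[
\ord_P(E|_{\wh S})\leq\ord_P(\Theta|_{\wh S})=1-a_P+\nu(\tau_L|_{S_i},P)\leq b_P .
\]

\step{3}{Conclusion}
By \eqref{phiE}, we also have $\ord_P(E|_{\wh S})=\nu(\varphi_\ep|_{S_i},P)\leq\sigma_P$. Hence \eqref{van} shows that the divisor
\[
D_u:=\frac1m\Div(p^*u|_{\wh S})-E|_{\wh S}
\]
satisfies $h_*D_u\geq0$. Its class is $\{f^*\eta-\ep p^*\omega\}|_{\wh S}$, so $-D_u$ is $h$-nef. A second application of the negativity lemma gives $D_u\geq0$. In view of \eqref{phiE}, this is \eqref{bound} on $S_i$.
\end{proof}

Next we pass from \eqref{klteq} to the log canonical class $F$. For nef $F$, this is the reduction made in \cite[Theorem~5.1]{CP} and \cite[Theorem~3.1]{LWZZ}.

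\begin{prop}\label{propmult}
If $F-\delta S$ is pseudo-effective for some $0<\delta<1$, then $\nu(\varphi_0,\Gamma)=\sigma(F,\Gamma)$ for every prime divisor $\Gamma$ over $X$.
\end{prop}

\begin{proof}
For $0<t<\delta$, the class of $F-tS$ is pseudo-effective, and the current $(1-t)[S]+dd^c\varphi_L$ is klt. Adding $t\log|f_S|^2$ to a minimal weight on $F-tS$ gives a psh weight on $F$. By \eqref{klteq} and convexity,
\begin{align*}
\nu(\varphi_0,\Gamma)&\leq\sigma(F-tS,\Gamma)+t\ord_\Gamma S\\
&\leq\Bigl(1-\frac t\delta\Bigr)\sigma(F,\Gamma)+\frac t\delta\,\sigma(F-\delta S,\Gamma)+t\ord_\Gamma S .
\end{align*}
We let $t\to0$. The opposite inequality always holds.
\end{proof}

\section{Local extensions}\label{seclift}

The weights that we shall use may be identically $-\infty$ on $S$, so the Ohsawa--Takegoshi theorem does not directly provide local extensions of $u$. We obtain them from the adjoint ideal of an approximating weight.

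\begin{lem}\label{lift}
Let $u\in H^0(S,mF|_S)$ satisfy \eqref{bound} for all $\ep>0$. Let $\phi$ be a quasi-psh weight on $F$ such that $\nu(\phi,\Gamma)\leq\sigma(F,\Gamma)$ for all $\Gamma$ over $X$. Let $0<c<m$, $0<c'<\lambda$ and $0<b<1$, and put $\psi:=c\phi+c'\varphi_L$. Then there are holomorphic extensions $u_j$ of $u$, defined on the members $\Omega_j$ of a finite open cover of $X$, such that
\begin{equation}\label{liftint}
|u_j|^2|f_S|^{2b-2}e^{-\psi}\in L^1_\loc,\qquad |u_j-u_l|^2|f_S|^{-2}e^{-\psi}\in L^1_\loc .
\end{equation}
\end{lem}

\begin{proof}
Fix $r>1$ and $m'$ such that $rc<m'<m$ and $rc'<\lambda$. Let $k$ be a large integer, to be chosen in Step~3. Put
\[
\mathfrak a:=\cI(k\phi),\qquad\mathfrak b:=\cI(k\varphi_L),\qquad
\tau:=\frac ck\log|\mathfrak a|^2+\frac{c'}k\log|\mathfrak b|^2 .
\]
The definition of multiplier ideals and H\"older's inequality give
\begin{equation}\label{equi}
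e^{\tau-\psi}\in L^{k/(c+c')}_\loc .
\end{equation}

\step{1}{Vanishing on a resolution}
Let $\mu:\wt X\to X$ be a log resolution of $\mathfrak a$, $\mathfrak b$ and $S$. Write $\mathfrak a\cO_{\wt X}=\cO(-kN)$ and $\mathfrak b\cO_{\wt X}=\cO(-kN')$, and set
\[
\Delta:=\mu^*S-K_{\wt X/X}+rc'N' .
\]
We have $\ord_\Gamma N'\leq\nu(\varphi_L,\Gamma)$ and $rc'<\lambda$. By \eqref{lc2}, all coefficients of $\Delta$ are therefore at most $1$, and the coefficient of $\Gamma$ equals $1$ exactly when $A_X(\Gamma)=\ord_\Gamma S$. Such divisors lie over $S$, and they include the strict transforms of the $S_i$. Let $S_0$ be the sum of those among them which are not components of $N$, and define
\[
R:=\lfloor\Delta+rcN\rfloor-S_0 .
\]
This divisor has no component in common with $S_0$, and its negative part is exceptional. Its positive part is supported on $N$. Since $\lfloor1+x\rfloor\leq\lceil y\rceil$ whenever $x<y$, we have $R\leq\lceil m'N\rceil$.

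For each of the finitely many components $\Gamma$ of $N$, we have $\ord_\Gamma N\leq\nu(\phi,\Gamma)\leq\sigma(F,\Gamma)$. Hence $\mu^*\varphi_\ep\leq\frac{m'}m\log|s_N|^2+O(1)$ for small $\ep$, and \eqref{bound} yields
\begin{equation}\label{uN}
|\mu^*u|\leq C|s_N|^{m'}\qquad\text{on }\mu^{-1}(S).
\end{equation}
The divisors $S_0$ and $N$ have normal crossings and no common component. It follows that $\mu^*u|_{S_0}$ is divisible by the equation of $\lceil m'N\rceil$. In particular, it defines a section of $\cO_{S_0}(\mu^*(mF)-R)$.

\step{2}{Lifting}
We have
\[
-R-S_0=K_{\wt X/X}-\mu^*S-\lfloor rcN+rc'N'\rfloor,
\]
and $-N$, $-N'$ are $\mu$-nef. The relative Kawamata--Viehweg theorem gives $R^1\mu_*\cO(-R-S_0)=0$; this is the local vanishing theorem for multiplier ideals \cite[\S9.4]{Laz}. Over a small open set $\Omega_j$, our section therefore extends to a section of $\mu^*(mF)-R$. The negative part of $R$ being exceptional, this extension equals $\mu^*u_j$ for a holomorphic section $u_j$ of $mF$ on $\Omega_j$.

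If the strict transform of $S_i$ lies in $S_0$, then $u_j=u$ on $S_i\cap\Omega_j$. Otherwise it is a component of $N$, and it occurs in $R$ with positive coefficient. Then $u_j$ vanishes on $S_i$, and so does $u$ by \eqref{uN}. Thus $u_j$ extends $u$.

By construction,
\[
\Div(\mu^*u_j)\geq\lfloor\Delta+rcN\rfloor-S_0,\qquad
\Div\bigl(\mu^*(u_j-u_l)\bigr)\geq\lfloor\Delta+rcN\rfloor .
\]
The measure $|f_S|^{-2}e^{-r\tau}dV$ pulls back to a measure comparable to $|s_{\Delta+rcN}|^{-2}dV$, and $\mu^*f_S$ vanishes on $S_0$. Hence \eqref{liftint} holds with $r\tau$ in place of $\psi$.

\step{3}{Return to the weight $\psi$}
Where $r\tau\leq\psi$, we have $e^{-\psi}\leq e^{-r\tau}$, and Step~2 applies. Where $r\tau>\psi$, we have
\[
e^{-\psi}\leq e^{\frac r{r-1}(\tau-\psi)} .
\]
The functions $|u_j|^2|f_S|^{2b-2}$ and $|u_j-u_l|^2|f_S|^{-2}$ belong to $L^s_\loc$ for some $s>1$ which depends only on $b$. We choose $k\geq(c+c')\frac r{r-1}\frac s{s-1}$, and conclude by \eqref{equi} and H\"older's inequality.
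\end{proof}

Given local extensions $u_j$ and a partition of unity $(\vartheta_j)$, we define
\begin{equation}\label{alpha}
U:=\sum_j\vartheta_j\frac{u_j}{f_S},\qquad
\alpha:=\sum_j\dbar\vartheta_j\wedge\frac{u_j-u_l}{f_S}\quad\text{on }\Omega_l .
\end{equation}
Then $U$ is an $M$-valued $(n,0)$-form with poles along $S$. The form $\alpha$ is smooth on $X$ and equals $\dbar U$ outside $S$. Its class
\[
o(u):=[\alpha]\in H^1(X,K_X+M)
\]
is the image of $u$ under the connecting homomorphism. It does not depend on the $u_j$, and it vanishes if and only if $u$ extends to $X$.

\section{Extension of pluricanonical forms, I}\label{secI}

In this section $K_X+M=mF-S$ is pseudo-effective. The argument is a variant of the proof of \cite[Theorem~5.4]{CP}, which rests on \cite{DHP,CDM}. Since we need no estimate for the extension, a convex weight can replace the twisted curvature inequality.

\begin{thm}\label{thmI}
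Assume that $F-\frac1mS$ is pseudo-effective. If $u\in H^0(S,mF|_S)$ satisfies \eqref{bound} for all $\ep>0$, then $u$ extends to $X$.
\end{thm}

\begin{proof}
\step{1}{A smooth extension}
By Proposition~\ref{propmult}, we can apply Lemma~\ref{lift} with $\phi=\varphi_0$, $c=m-\frac12$, $c'=1$ and $b=\frac1{2m}$. Let $\varphi_M:=(m-1)\phi+\varphi_L$. The forms \eqref{alpha} then satisfy
\begin{equation}\label{two}
\int_X|\alpha|^2e^{-\varphi_M}<\infty,\qquad
\int_X|U|^2|f_S|^{1/m}e^{-\phi/2-\varphi_M}<\infty .
\end{equation}

\step{2}{Construction of metrics}
Let $\phi'$ be a psh weight on $F-\frac1mS$. Choose decreasing approximations $\phi_k$, $\phi_k'$, $\varphi_{L,k}$ of $\phi$, $\phi'$, $\varphi_L$ as in (iii) of Section~\ref{secpre}. They are smooth on a Zariski open set $X_k\subset X\setminus S$, which carries a complete K\"ahler metric \cite{Dem82}. Define a function and a weight on $M$ by
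\[
\Psi_k:=\phi_k'+\frac1m\log|f_S|^2-\phi_k,\qquad
H_k:=\varphi_{L,k}+(m-1)\log\bigl(e^{\phi_k}+|f_S|^{2/m}e^{\phi_k'}\bigr).
\]
The $\Psi_k$ converge almost everywhere to a function $\Psi$ which is finite almost everywhere. We have $\varphi_M\leq H_k\leq C$, with $C$ independent of $k$. On $X_k$, a direct computation gives
\[
\sqrt{-1}\partial\dbar H_k\geq(m-1)\frac{e^{\Psi_k}}{(1+e^{\Psi_k})^2}\sqrt{-1}\partial\Psi_k\wedge\dbar\Psi_k-\ep_k\omega
\]
for a sequence of positive numbers $\ep_k\to0$.

Let $t>0$. Since $e^{\Psi_k/2}\leq C|f_S|^{1/m}e^{-\phi/2}$, the second integral in \eqref{two} shows that
\begin{equation}\label{shell}
\int_{\{\Psi_k\geq-t-1\}}|U|^2e^{-H_k}\leq C_t,
\end{equation}
where $C_t$ denotes a constant which depends on $t$ but not on $k$.

\step{3}{Approximate solutions}
Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. We apply Lemma~\ref{L2} on $X_k$ to
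\[
\zeta:=\dbar\bigl(\chi(\Psi_k+t)U\bigr)=\dbar\Psi_k\wedge\chi'(\Psi_k+t)U+\chi(\Psi_k+t)\alpha .
\]
The first term is supported in $\{-t-1\leq\Psi_k\leq-t\}$. There the coefficient of $\sqrt{-1}\partial\Psi_k\wedge\dbar\Psi_k$ in the curvature bound is at least a positive constant depending only on $t$. By \eqref{two} and \eqref{shell}, we obtain $\zeta=\dbar v+w$, where $v$ is square integrable and
\begin{equation}\label{error}
\int_X|w|^2e^{-H_k}\leq C_t\,\ep_k+2\int_{\{\Psi_k<-t\}}|\alpha|^2e^{-\varphi_M}.
\end{equation}

\step{4}{Vanishing of the obstruction}
On $X_k$ we have
\[
\alpha-w=\dbar\bigl((1-\chi(\Psi_k+t))U+v\bigr).
\]
By \eqref{shell} and the bound $H_k\leq C$, both $\alpha-w$ and the form in parentheses are square integrable for smooth metrics. The equation therefore holds on all of $X$ \cite{Dem82}. Consequently, for a fixed smooth metric on $M$, the forms $\alpha$ and $w$ have the same harmonic projection $\alpha_0$. Letting $k\to\infty$ in \eqref{error}, we find
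\[
\|\alpha_0\|^2\leq C\int_{\{\Psi\leq-t\}}|\alpha|^2e^{-\varphi_M},
\]
with $C$ independent of $t$. The right-hand side tends to $0$ as $t\to\infty$. Hence $o(u)=0$.
\end{proof}

\section{Extension of pluricanonical forms, II}\label{secII}

We turn to the remaining case. The idea of reading the obstruction on the fibres of a Mori-type fibration appears in \cite[Proposition~2.1]{Fuj} for nef dlt pairs. Here the birational map that we use need not preserve $F$. Lemma~\ref{lift} will allow us to transfer the obstruction class nevertheless.

\begin{thm}\label{thmII}
Assume that $F$ is pseudo-effective and that $F-\frac1mS$ is not. If $u\in H^0(S,mF|_S)$ is constant on links and satisfies \eqref{bound} for all $\ep>0$, then $u$ extends to $X$.
\end{thm}

\begin{proof}
\step{1}{The fibration}
Let $t>0$ be the smallest number for which
\[
\xi:=c_1\Bigl(F-\frac1mS\Bigr)+t\{\omega\}
\]
is pseudo-effective. Then $\xi$ is not big. Choose $\tau_L\geq\varphi_L$ with analytic singularities such that $dd^c\tau_L\geq-\frac t2\omega$. We apply Theorem~\ref{hx} to the klt K\"ahler current $(1-\frac1m)[S]+dd^c\tau_L+t\omega$. Since $\xi$ is not big, we have
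\[
d:=n-\dim Z\geq1 .
\]
The divisor $E_1:=mE+K_{\wh X/X}$ is effective and $q$-exceptional. Consider the line bundles
\[
D:=K_{\wh X}+p^*M,\qquad G:=\lceil E_1\rceil-D .
\]
By \eqref{zar}, their classes are
\begin{align}
c_1(D)&=m\{f^*\eta\}+\{E_1\}-mt\{p^*\omega\},\label{cD}\\
c_1(G)&=\{\lceil E_1\rceil-E_1\}+mt\{p^*\omega\}-m\{f^*\eta\}.\label{cG}
\end{align}
The pull-back $H^1(X,K_X+M)\to H^1(\wh X,D)$ is an isomorphism. It thus suffices to show that $\wh o:=p^*o(u)$ is zero.

\step{2}{The obstruction is locally trivial over $X'$}
Fix a K\"ahler form $\wh\omega\geq p^*\omega$ on $\wh X$. The pull-back by $q$ of a K\"ahler class is big \cite{DP}. Hence there are a K\"ahler form $\omega'$ on $X'$ and a quasi-psh function $\gamma$ on $\wh X$ such that
\[
q^*\omega'+dd^c\gamma\geq\wh\omega .
\]
We make the following choices, in this order:
\begin{itemize}
\item $r>1$ such that $r(m-1)<m$ and $r<\lambda$;
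\item $\kappa>0$ such that $e^{-\kappa\gamma}\in L^{r/(r-1)}(\wh X)$;
\item $\ep>0$ such that $(m-1)\ep\leq\kappa/2$.
\end{itemize}
Let $\psi_\ep:=(m-1)\varphi_\ep+\varphi_L$, which is a weight on $M$. We apply Lemma~\ref{lift} with $\phi=\varphi_\ep$, $c=r(m-1)$ and $c'=r$. It gives a smooth representative $\alpha$ of $o(u)$ such that $\int_X|\alpha|^2e^{-r\psi_\ep}<\infty$. The $L^2$ norm of an $(n,1)$-form decreases when the metric increases, so the same integral for $p^*\alpha$, computed with $\wh\omega$, is finite. By H\"older's inequality,
\[
\int_{\wh X}|p^*\alpha|^2e^{-p^*\psi_\ep-\kappa\gamma}\,dV_{\wh\omega}<\infty .
\]

Let $V\subset X'$ be a small Stein open set on which $\omega'=dd^c\varrho$, with $\varrho$ bounded. On the weakly pseudoconvex manifold $q^{-1}(V)$, the weight $p^*\psi_\ep+\kappa(\gamma+q^*\varrho)$ on $p^*M$ has curvature at least $\frac\kappa2\wh\omega$. By the $L^2$ existence theorem \cite{Dem82}, the form $p^*\alpha$ is $\dbar$-exact on $q^{-1}(V)$. Thus $\wh o$ maps to zero in $H^0(X',R^1q_*\cO(D))$. By the Leray spectral sequence, it comes from $H^1(X',q_*\cO(D))$.

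\step{3}{Removing the exceptional divisor}
Let $s\neq0$ be a section of $D$ over the preimage of a connected open subset of $X'$. By \eqref{cD}, the divisor $E_1-\Div(s)$ is $q$-nef, and $q_*(\Div(s)-E_1)\geq0$. The negativity lemma gives $\Div(s)\geq E_1$, hence $\Div(s)\geq\lceil E_1\rceil$. This means that the inclusion $\cO(-G)\subset\cO(D)$ induces an equality
\[
q_*\cO(-G)=q_*\cO(D).
\]
By Step~2, it follows that $\wh o$ is the image of a class
\[
o'\in H^1(\wh X,-G).
\]

\step{4}{Direct images of $-G$}
The class $\{p^*\omega\}$ is big, so there is a quasi-psh function $\gamma_1$ such that $p^*\omega+dd^c\gamma_1$ is a K\"ahler current. For $0<\kappa_1<1$, so is $p^*\omega+\kappa_1dd^c\gamma_1$. Let $W\subset Z$ be a Stein open set on which $\eta$ has a potential. By \eqref{cG}, the bundle $G$ has a weight on $f^{-1}(W)$ with curvature
\[
\bigl[\lceil E_1\rceil-E_1\bigr]+mt\,(p^*\omega+\kappa_1dd^c\gamma_1).
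\]
The divisor here is snc with coefficients in $[0,1)$. For small $\kappa_1$, the multiplier ideal of this weight is therefore trivial. Nadel's vanishing theorem gives
\[
R^jf_*\cO(K_{\wh X}+G)=0\qquad\text{for }j>0 .
\]
Put $\mathcal G:=f_*\cO(K_{\wh X}+G)$, and let $\mathcal K_Z^\bullet$ be the dualizing complex of $Z$. Relative duality for the proper map $f$ \cite{RRV} now reads
\[
Rf_*\cO(-G)[n]\simeq R\mathcal Hom(\mathcal G,\mathcal K_Z^\bullet).
\]
The complex $\mathcal K_Z^\bullet$ has no cohomology in degrees below $-\dim Z$. Its cohomology in degree $-\dim Z$ is the canonical sheaf $\mathcal K_Z$, which is torsion-free. Hence $R^jf_*\cO(-G)=0$ for $j<d$, and
\[
R^df_*\cO(-G)\simeq\mathcal Hom(\mathcal G,\mathcal K_Z)
\]
is torsion-free. In particular $f_*\cO(-G)=0$, and so
\begin{equation}\label{leray}
H^1(\wh X,-G)=H^0\bigl(Z,R^1f_*\cO(-G)\bigr).
\end{equation}
If $d\geq2$, this group is zero and the proof is complete.

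\step{5}{The case of relative dimension one}
Assume that $d=1$, and let $C$ be a general fibre of $f$. It is a smooth connected curve with trivial normal bundle. The image in $X'$ of a $q$-exceptional divisor has dimension at most $n-2$, so it does not dominate $Z$. Hence $C$ meets neither $E_1$ nor the exceptional locus of $p$. We may thus regard $C$ as a curve in $X$, transversal to $S$, near which
\[
-G=D=K_X+M=mF-S .
\]
By \eqref{cD}, we have $(K_X+M)\cdot C<0$. The deformations of $C$ fill an open set, so $F\cdot C\geq0$ and $L\cdot C\geq0$, and therefore $M\cdot C\geq0$. It follows that $C\simeq\mathbb P^1$, that $K_X\cdot C=-2$, and that $M\cdot C\in\{0,1\}$.

If $M\cdot C=1$, then $H^1(C,-G|_C)=H^1(\mathbb P^1,\cO(-1))=0$. If $M\cdot C=0$, then $F\cdot C=L\cdot C=0$ because $m>1$. Thus $S\cdot C=2$, and $C$ is a link. The restriction of $o'$ to $C$ is then the obstruction to extending $u|_{S\cap C}$ to a section of $mF|_C$. It vanishes because $u$ is constant on links.

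In both cases, $o'$ restricts to zero on the general fibre. By Grauert's base change theorem, the section of $R^1f_*\cO(-G)$ which corresponds to $o'$ in \eqref{leray} vanishes on a dense open subset of $Z$. This sheaf is torsion-free, so $o'=0$. Therefore $o(u)=0$.
\end{proof}

\begin{rmk}
The condition on links was used only for the general fibres of $f$, and $f$ does not depend on $u$. When these fibres are links, they define a bimeromorphic involution of the horizontal part of $S$. The condition then says that $u$ is invariant under this involution.
\end{rmk}

\section{End of the proofs and examples}\label{secend}

\begin{proof}[Proof of Theorem~\ref{main}]
If $F$ is not pseudo-effective, each of the three conditions means that $u=0$. Assume therefore that $F$ is pseudo-effective.

Let $s$ be a nonzero section of $mF$ on $X$. It is constant along every link, and $\frac1m\log|s|^2\leq\varphi_\ep+O(1)$ by minimality. Thus (a) implies (b). The bound \eqref{bound} forces $u$ to vanish on $S\cap\Bm(F)$, and it gives $\ord_P(u)\geq m\sigma_P$. Thus (b) implies (c). Proposition~\ref{propbound} shows that (c) implies (b). Finally, (b) implies (a) by Theorems~\ref{thmI} and~\ref{thmII}.
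\end{proof}

\begin{proof}[Proof of Corollary~\ref{cornef}]
We take $L=B+\pi^*A$ and $mF=m\pi^*F_Y+mE$. On a link $C$, the classes $\pi^*F_Y$ and $E$ have nonnegative degrees with sum zero. Both degrees therefore vanish, and a section of $m\pi^*F_Y$ on $X$ is constant along $C$.

Conversely, let $v\in H^0(S,m\pi^*F_Y|_S)$ be constant on links. Then so is $u:=s_{mE}\,v$. The class $c_1(\pi^*F_Y)+\ep\{\omega\}$ is K\"ahler, so $\varphi_\ep\geq\log|s_E|^2-O(1)$, and $u$ satisfies \eqref{bound}. By Theorem~\ref{main}, $u$ extends to $X$. The extension is divisible by $s_{mE}$, because $E$ is exceptional. The quotient restricts to $v$, because $E$ and $S$ have no common component.
\end{proof}

\begin{rmk}
If $(Y,\Delta_Y)$ is $\bbQ$-factorial and dlt, then $S$ lies in the support of $\pi^*\Delta_Y$. The pseudo-effectivity of $K_Y+(1-\delta)\Delta_Y$ then excludes links, and we recover \cite[Theorem~1.1]{CP} and \cite[Theorem~1.2]{LWZZ}. Links are also excluded if $(Y,\Delta_Y)$ is dlt and $K_Y+\Delta_Y$ is $\bbQ$-linearly equivalent to an effective divisor whose support contains $\lfloor\Delta_Y\rfloor$. Pulling sections back from $\lfloor\Delta_Y\rfloor$ to $S$, we recover \cite[Theorem~1.3]{LWZZ}.
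\end{rmk}

\begin{proof}[Proof of Corollary~\ref{corstrata}]
No component $S_i$ lies in $\Bm(F)$. Let $P$ be a prime divisor over $S_i$ with centre $W$. If $W$ is a stratum of $S+B$, then $W\not\subset\Bm(F)$. Every $\varphi_\ep$ is locally bounded outside $\Bm(F)$, by Demailly's approximation in the class $c_1(F)+\frac\ep2\{\omega\}$. Hence $\sigma_P=0$.

Otherwise, near a general point of $W$, there is a smooth hypersurface of $S_i$ which contains $W$ and has normal crossings with $(S-S_i+B)|_{S_i}$. Adding it to this boundary preserves log canonicity. The log discrepancy of $P$ for $(S_i,(S-S_i+B)|_{S_i})$ is therefore at least $1$, that is, $b_P\leq0$. In both cases \eqref{van} is empty.
\end{proof}

The first two examples concern the hypotheses of Theorem~\ref{main}.

\begin{ex}
Let $X$ be a curve of positive genus, let $S$ be a point, and let $L=0$. Then $F$ is ample and there are no links. By the residue theorem, every section of $K_X+S$ vanishes at $S$. So the theorem fails for $m=1$.
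\end{ex}

\begin{ex}\label{exdps}
Let $\Sigma$ be the ruled surface defined by the nonsplit extension of $\cO$ by $\cO$ on an elliptic curve. It has a section $C_0$ with trivial normal bundle and $K_\Sigma=-2C_0$, and $[C_0]$ is the only closed positive current in its class \cite[Example~1.7]{DPS94}. Take $X=\Sigma$, $S=C_0$ and $L=2C_0$. Then $L$ and $F=C_0$ are nef, there are no links, and $mF|_S$ is trivial for every integer $m\geq2$. Yet all sections of $mF$ vanish on $S$. So the metric hypothesis on $L$ cannot be replaced by nefness.
\end{ex}

The last example shows that Proposition~\ref{propmult} fails without its hypothesis. This is why Section~\ref{secII} avoids the minimal metric.

\begin{ex}\label{exmetric}
Let $H$ be an ample line bundle on the surface $\Sigma$ above, and let $h:X=\mathbb P(\cO\oplus H)\to\Sigma$. Let $S$ and $S_\infty$ be the two disjoint sections of $h$, where $S_\infty$ has normal bundle $H$. The bundle $L:=S_\infty+3h^*C_0$ is nef and big, so it has a psh weight with zero Lelong numbers, and \eqref{lc} holds. Since $K_X+S+S_\infty=h^*K_\Sigma$, we have $F=h^*C_0$. This bundle is nef, but every psh weight on it has Lelong number $1$ along $h^{-1}(C_0)$.
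\end{ex}

\end{document}
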